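\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wn}{Wind}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\S{\mathbb S}
\def\Z{\mathbb Z}
\def\CC{\mathcal C}
\def\F{\mathscr F}
\def\H{\mathcal H}
\def\J{\mathcal J}
\def\K{\mathcal K}
\def\M{\mathcal M}
\def\NN{\mathcal N}
\def\hh{\mathfrak h}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\op{\mathrm o}
\def\cl{\mathrm c}

\begin{document}

\title{Rydberg series and quantum defects for atoms and molecules:
an asymptotically periodic index theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
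\maketitle

\begin{abstract}
Rydberg's formula and the basic relations of multichannel quantum defect theory are derived
from the Schr\"odinger operator of an arbitrary neutral or positive atom or molecule with fixed nuclei.
At each discrete level of the residual ion, the scattering matrix has a limit from above.
Below the first level, the eigenvalues are counted exactly by a periodic index,
and their quantum defects converge to the eigenphases of this limit.
Below the other levels, the scattering matrix is asymptotically periodic.
Nothing is assumed about symmetry, degeneracy, dipole moments or threshold eigenvalues.
\end{abstract}

\section{Introduction}

Rydberg's formula states that the highly excited levels of an atom fall into series of the form
\begin{equation}\label{eq_Ryd}
E_n\simeq \Sigma-\frac{z^2}{2(n-\mu)^2}.
\end{equation}
Here $\Sigma$ is a level of the ion left behind by the outer electron, $z$ is the charge of this ion,
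and the \emph{quantum defect} $\mu$ is a constant of the series.
The formula was found empirically in \cite{Ry}, and was explained in \cite{Har} for one electron in a central field with a Coulomb tail.
Seaton showed that $\pi\mu$ is then the limit of a phase shift at the threshold \cite{Se1},
a relation which plays the role of Levinson's theorem for attractive Coulomb fields.
Its extension to several channels has become a standard tool of atomic and molecular spectroscopy,
for which we refer to the reviews \cite{GJ,Se2}.

These derivations replace the many-electron problem by a system of radial equations,
usually finite and purely Coulombic outside a ball.
Much less has been proved for the Schr\"odinger operator itself.
It has infinitely many eigenvalues \cite{Zh}, and asymptotic formulas for their counting function are available \cite{VZ}.
However, even a formula with a bounded remainder would not show that the quantum defects converge.
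On the other side of the threshold, the one-body problem is treated in \cite{DS,FS},
and the many-body problem in the monograph \cite{SW}, which is the closest earlier work.
The resolvent estimates of these works avoid the half-line on which the eigenvalues accumulate.
To the best of our knowledge, \eqref{eq_Ryd} has remained unproved even for helium.

The aim of this paper is to prove \eqref{eq_Ryd}, Seaton's relation and its multichannel version
for all neutral or positive atoms and molecules with fixed nuclei.
The guiding idea comes from Inoue and Richard \cite{IR}.
Topological forms of Levinson's theorem, such as the recent one in \cite{ACLR}, normally deal with finitely many eigenvalues.
For the inverse square potential, it is shown in \cite{IR} that an infinite sequence can be handled as well.
In a suitable energy variable the symbol of the problem is periodic or asymptotically periodic,
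and an index of its periodic part gives the number of eigenvalues per period.
In \cite{IR} the variable is the logarithm of the energy and the symbol is explicit.
Here the variable is the effective quantum number, and the main task is to produce an asymptotically periodic symbol
from an operator which cannot be solved.

Let us describe the results, with the precise setting postponed to Section \ref{sec_model}.
We fix a discrete level $\Sigma$ of the ion, measure energies from this level, and choose units in which
the levels of the outer electron in a pure Coulomb field are $-1/n^2$.
A negative energy is written $E=-\nu^{-2}$ with $\nu>0$.
The scattering matrix $S(E)$ is taken relative to Coulomb scattering.

Section \ref{sec_one} deals with the pure Coulomb operator.
We show that its weighted resolvent is asymptotically periodic in $\nu$, in operator norm.
The weight is weak enough for dipole interactions, and the estimate is uniform in the angular momentum.

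In Section \ref{sec_I} the many-electron operator is reduced to a short-range perturbation of the Coulomb operator.
In Section \ref{sec_II} we deduce that $S(E)$ has a unitary limit $S(0)$ as $E\searrow0$.
These two sections adapt to our setting a strategy used in \cite{SW}, including the removal of threshold eigenvalues.

The main results are in Section \ref{sec_per} and concern negative energies.
If $\Sigma$ is the ground state energy of the ion, the number $\NN(\nu)$ of eigenvalues below $-\nu^{-2}$ satisfies
\begin{equation}\label{eq_intro}
\NN(\nu)=2\dim\ker(H_{N-1}-\Sigma)\sum_{1\le n<\nu}n^2+\xi(\nu)
\end{equation}
for all large $\nu$ such that $\e^{-2\pi i\nu}$ is at distance at least $C\nu^{-1/16}$ from the spectrum of $S(0)$.
Here $H_{N-1}$ is the operator of the ion, and $\xi$ is a $1$-periodic index whose jumps are the multiplicities of the eigenvalues of $S(0)$,
see Theorem \ref{thm_index}.
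Thus each eigenvalue $\e^{2\pi i\mu}\ne1$ of $S(0)$ generates Rydberg series with defect $\mu$.
If $\Sigma$ is an excited level, Theorem \ref{thm_per} shows that $S(-\nu^{-2})$ is asymptotic to the periodic function predicted in \cite{Se2}.

In Section \ref{sec_atom} we finally consider atoms.
In each symmetry class without open channel, all but finitely many eigenvalues belong to finitely many series \eqref{eq_Ryd}.
In a class with open channels, the number of series appears as a winding number, see Theorem \ref{thm_atom}.

Some questions are left open. The exponent $1/16$ has not been optimized, and we do not obtain the correction of order $n^{-2}$ due to Ritz.
The integer part of the quantum defects is not computed.
Moving nuclei, and levels embedded in the continuous spectrum of the ion, are not considered.

\section{The model}\label{sec_model}

In this section we introduce the operators and recall the known facts which will be used.

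Consider finitely many nuclei of charges $Z_\alpha>0$ at points $q_\alpha\in\R^3$, and $N\ge2$ electrons, with
$$
z:=\sum_\alpha Z_\alpha-N+1>0.
$$
For $k\in\{N-1,N\}$ let
$$
H_k:=\sum_{j=1}^k\Big(-\Delta_{x_j}-\frac2z\sum_\alpha\frac{Z_\alpha}{|x_j-q_\alpha|}\Big)+\frac2z\sum_{1\le i<j\le k}\frac1{|x_i-x_j|}
$$
act in $\bigwedge^kL^2(\R^3;\C^2)$, with the Sobolev space of order $2$ as domain.
Energies in atomic units are obtained by multiplying by $z^2/2$.
The essential spectrum of $H_N$ starts at $\inf\sigma(H_{N-1})$.
The operator $H_{N-1}$ has infinitely many eigenvalues below its own essential spectrum,
and the corresponding eigenfunctions decay exponentially, see \cite{HS,Zh}.
We fix one of these eigenvalues, call it $\Sigma$, and set
$$
H:=H_N-\Sigma,\qquad \H:=\textstyle\bigwedge^NL^2(\R^3;\C^2).
$$
On each space of functions we denote by $\rho$ the multiplication by $\langle\cdot\rangle=(1+|\cdot|^2)^{1/2}$, and we set $w:=\rho^{-1}$.
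A subscript $s\in\R$ indicates the weighted space with norm $\|\rho^s\cdot\|$.

The comparison operator is built from $h_0:=-\Delta-2/|x|$ in $L^2(\R^3)$, whose spectrum is $\{-n^{-2}\mid n\ge1\}\cup[0,\infty)$.
For $E\in\sigma(h_0)$ let $\varphi_\ell(E,\cdot)$ be the solution of
\begin{equation}\label{eq_rad}
-u''+\Big(\frac{\ell(\ell+1)}{r^2}-\frac2r-E\Big)u=0
\end{equation}
which behaves like $\mathsf a_\ell(E)^{1/2}\,2^{\ell+1/2}r^{\ell+1}/(2\ell+1)!$ at $r=0$. Here
$$
\mathsf a_\ell(E):=\prod_{p=1}^\ell(1+p^2E)\ \text{ if }E\le0,\qquad
\mathsf a_\ell(E):=\frac{\prod_{p=1}^\ell(1+p^2E)}{1-\e^{-2\pi/\sqrt E}}\ \text{ if }E>0 .
$$
The following facts are classical \cite{BS,Se2}.
For $\ell<n$ the function $(2/n^3)^{1/2}\varphi_\ell(-n^{-2},\cdot)$ is a normalized eigenfunction, and it vanishes for $\ell\ge n$.
One has $\varphi_\ell(0,r)=\sqrt r\,J_{2\ell+1}(\sqrt{8r})$. For $k>0$ one has
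\begin{equation}\label{eq_asym}
\sqrt{\pi k}\,\varphi_\ell(k^2,r)=\sin\Big(kr+\tfrac1k\ln(2kr)-\tfrac{\pi\ell}2+\arg\Gamma(\ell+1-\tfrac ik)\Big)+o(1)
\end{equation}
as $r\to\infty$. Define $\F_0(E)$, with values in $L^2(\S^2)$, by
$$
\F_0(E)\big(r^{-1}u(r)Y\big):=\Big(\int_0^\infty\varphi_\ell(E,r)u(r)\,\d r\Big)Y
$$
for any spherical harmonic $Y$ of degree $\ell$. Then the spectral measure of $h_0$ is
\begin{equation}\label{eq_spec}
\F_0(t)^*\F_0(t)\,\d\varsigma(t),\qquad \varsigma:=\sum_{n\ge1}2n^{-3}\delta_{-1/n^2}+1_{(0,\infty)}(t)\,\d t .
\end{equation}

We also need the limiting absorption principle in the following form.
For $s>3/4$, the compact operator $w^s(h_0-E)^{-1}w^s$ extends norm continuously from the open to the closed quadrant $\{\Re E\ge0,\ \Im E\ge0\}$.
At $E=0$ this is \cite[Thm.~1.1]{FS}.
We write $R_0(E):=(h_0-E-i0)^{-1}$ for real $E$ which is not an eigenvalue.

Let us now introduce the channels. We set
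$$
\CC:=\Ran1_{(-\infty,\Sigma]}(H_{N-1})\otimes\C^2=\CC_\op\oplus\CC_\cl,\qquad \CC_\cl:=\ker(H_{N-1}-\Sigma)\otimes\C^2 .
$$
These spaces are finite dimensional. Just below $\Sigma$, the channels in $\CC_\op$ are open and those in $\CC_\cl$ are closed.
Accordingly, the space of amplitudes splits as $\hh:=L^2(\S^2;\CC)=\hh_\op\oplus\hh_\cl$.
With the matrix $\mathsf e:=\Sigma-H_{N-1}\ge0$ acting in $\CC$, we set
$$
\K:=L^2(\R^3;\CC),\qquad h:=h_0-\mathsf e,\qquad \J:=\sqrt N\,P_{\rm as}\,\iota:\K\to\H .
$$
Here $\iota$ is the inclusion of $\K$ in the space of functions of $(y,x)\in\R^{3(N-1)}\times\R^3$ and of the spins,
and $P_{\rm as}$ is the antisymmetrizer.

Fix $E_0>0$ smaller than the nonzero eigenvalues of $\mathsf e$; it will be decreased later.
We call $E\in[-E_0,E_0]$ \emph{admissible} if it is not of the form $-n^{-2}$.
For such $E$ we set $R(E):=R_0(E+\mathsf e)$ and $\F(E):=\F_0(E+\mathsf e)$, where $\F(E)$ is $0$ on the closed channels if $E<0$.
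Thus $\F(E)$ has values in $\hh$ if $E\ge0$ and in $\hh_\op$ if $E<0$, and
\begin{equation}\label{eq_Im}
R(E)-R(E)^*=2\pi i\,\F(E)^*\F(E).
\end{equation}
Since $E$ is not an eigenvalue of $h$, the operators $\varepsilon(h-E\mp i\varepsilon)^{-1}$ tend strongly to $0$ as $\varepsilon\searrow0$. It follows that
\begin{equation}\label{eq_U}
u\in\K,\ \ g\in\K_1,\ \ (h-E)u=g\quad\Longrightarrow\quad u=R(E)g\ \text{ and }\ \F(E)g=0 .
\end{equation}

We use the stationary definition of the scattering matrix.
A \emph{scattering state} at an admissible energy $E\ne0$ is a weak solution $\psi\in\H_{-1}$ of $H\psi=E\psi$ of the form
\begin{equation}\label{eq_state}
\psi=\J\big(\F(E)^*a+R(E)g\big)+\psi_0,\qquad g\in\K_1,\quad\psi_0\in\H ,
\end{equation}
with $a\in\hh$ if $E>0$ and $a\in\hh_\op$ if $E<0$.
Its incoming amplitude is $a$, and in view of \eqref{eq_Im} its outgoing amplitude is $a+2\pi i\F(E)g$.
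If each $a$ determines a unique state and a unique outgoing amplitude, the latter is denoted by $S(E)a$.
The eigenvalues of $S(E)$ are the numbers $\e^{2i\delta}$, with $\delta$ the phase shifts relative to the Coulomb waves \eqref{eq_asym}.

Finally, any closed subgroup of $O(3)\times SU(2)$ which preserves the nuclear potential acts on all these spaces.
The operators constructed in Sections \ref{sec_I} to \ref{sec_per} commute with this action.
The results of these sections therefore also hold after restriction to a \emph{symmetry class}, by which we mean an isotypic component.

\section{The one-electron case}\label{sec_one}

This section contains three estimates for $h_0$. In each of them the point is the uniformity in $\ell$.

\begin{lemma}\label{lem_F}
The operators $\F_0(E)w$ are compact, have norm at most $1$, and depend norm continuously on $E\ge0$.
For $E\in\sigma(h_0)$ with $|E|\le1$ one has
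$$
\big\|\big(\F_0(E)-\F_0(0)\big)w\big\|\le C|E|^{1/30}.
$$
\end{lemma}

\begin{proof}
Since $w\le|x|^{-1}$, it is enough to study the functions $f_\ell(E):=r^{-1}\varphi_\ell(E,\cdot)$ in $L^2(\R_+)$.
Set $m:=2\ell+1$. We first check that
\begin{equation}\label{eq_norm}
\|f_\ell(E)\|^2\le1/m=\|f_\ell(0)\|^2 .
\end{equation}
The equality follows from $\int_0^\infty J_m(t)^2\,\d t/t=1/(2m)$.
For $E=-n^{-2}$ the inequality follows from the expectation value $\langle r^{-2}\rangle=n^{-3}(\ell+\frac12)^{-1}$, see \cite[\S3]{BS}.
For $E=k^2$ we integrate the derivative of the Wronskian of the Coulomb functions of real orders $\ell$ and $\ell'$,
use \eqref{eq_asym}, and let $\ell'\to\ell$. This gives
$$
\|f_\ell(k^2)\|^2=\frac1{\pi m}\Big(\frac\pi2+\sum_{p>\ell}\frac k{1+p^2k^2}\Big)\le\frac1m .
$$
So $\F_0(E)w$ is compact and of norm at most $1$.
For $E>0$, both the norm and the pointwise values of $f_\ell(E)$ are continuous in $E$, hence $f_\ell$ is continuous in $L^2(\R_+)$.
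By \eqref{eq_norm} this continuity is uniform in $\ell$.

For the last statement, \eqref{eq_norm} allows us to assume that $\ell\le|E|^{-1/4}$ and that $E$ is small.
Then $\mathsf a_\ell(E)=1+O(|E|^{1/4})$.
Write $\varphi_\ell(E,r)=(\mathsf a_\ell(E)\,r)^{1/2}y(t)$ with $t=\sqrt{8r}$.
Equation \eqref{eq_rad} becomes Bessel's equation of order $m$ with right-hand side $-Et^2y/16$, and therefore
\begin{equation}\label{eq_Volt}
y(t)=J_m(t)-\frac{\pi E}{32}\int_0^t\big(Y_m(t)J_m(s)-J_m(t)Y_m(s)\big)s^3y(s)\,\d s .
\end{equation}
The function $\eta(t):=\sqrt t\,|H^{(1)}_m(t)|$ decreases to $\sqrt{2/\pi}$, and $\sqrt t\,|H_0^{(1)}(t)|\le\sqrt{2/\pi}$, see \cite[\S13.74]{Wa}.
The addition theorem \cite[\S11.3]{Wa} gives
$$
J_m(t)H^{(1)}_m(t)=\frac1\pi\int_0^\pi H_0^{(1)}\big(2t\sin\tfrac\phi2\big)\cos(m\phi)\,\d\phi .
$$
Hence $\eta|J_m|\le C$ and $J_m(t)^2\le Ct^{-1/2}$, with $C$ independent of $m$.
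For $s\le t$ we infer that
$$
|Y_m(t)J_m(s)|+|J_m(t)Y_m(s)|\le Cs^{-1/2}\eta(s)/\eta(t).
$$
Gronwall's lemma, applied to $\eta y$ in \eqref{eq_Volt}, now yields $|y(t)-J_m(t)|\le C|E|t^{7/2}$ as long as $|E|t^{7/2}\le1$.

Set $T:=|E|^{-4/15}$ and note that $\d r/r=2\,\d t/t$.
The part of $f_\ell(E)-f_\ell(0)$ in $\{t<T\}$ has norm $O(|E|^{1/15})$.
The part of $f_\ell(0)$ in $\{t>T\}$ has norm $O(T^{-1/4})=O(|E|^{1/15})$.
By \eqref{eq_norm} we conclude that
$$
\|f_\ell(E)-f_\ell(0)\|^2\le2\big\langle f_\ell(0),f_\ell(0)-f_\ell(E)\big\rangle\le C|E|^{1/15}.\qedhere
$$
\end{proof}

All the periodicity in this paper comes from the function
\begin{equation}\label{eq_c}
c(\nu):=\pi\big(i+\cot(\pi\nu)\big)=\frac{2\pi i}{1-\e^{-2\pi i\nu}} .
\end{equation}
For a fixed angular momentum, its appearance in the Coulomb Green function is well known \cite{Se2}.
We need it in operator norm.

\begin{proposition}\label{prop_per}
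Let $\nu\ge2$ with $\nu\notin\Z$, and let $n$ be an integer nearest to $\nu$. Then
$$
\big\|w\big(R_0(-\nu^{-2})-R_0(0)+c(\nu)\,\F_0(-n^{-2})^*\F_0(-n^{-2})\big)w\big\|\le C\nu^{-1/16}.
$$
\end{proposition}

\begin{proof}
Set $\Phi(t):=w\F_0(t)^*\F_0(t)w$, so that $\Phi(t)-\Phi(0)=O(|t|^{1/30})$.
Let $E=-\nu^{-2}$, where $\nu$ is either real or on the ray $\arg\nu=\pi/4$.
By \eqref{eq_spec} one has $w(h_0-E)^{-1}w=\kappa(E)\Phi(0)+Q(E)$ with
$$
\kappa(E):=\int_{t\le1}\frac{\d\varsigma(t)}{t-E},\qquad
Q(E):=\int_{t\le1}\frac{\Phi(t)-\Phi(0)}{t-E}\,\d\varsigma(t)+w\frac{1_{(1,\infty)}(h_0)}{h_0-E}w .
$$
Let $\Psi:=\Gamma'/\Gamma$ and let $\gamma$ be Euler's constant.
The partial fraction expansion of $\Psi$, the reflection formula and Stirling's formula give
\begin{align*}
\kappa(E)&=\ln(1+\nu^2)-\Psi(1+\nu)-\Psi(1-\nu)-2\gamma\\
&=-\pi\cot(\pi\nu)-2\gamma+O(|\nu|^{-1}).
\end{align*}
The integral defining $Q(0)$ converges absolutely, and
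$$
Q(E)-Q(0)=\sum_{p\ge1}\frac{2p}{p^2-\nu^2}\big(\Phi(-p^{-2})-\Phi(0)\big)+O(|\nu|^{-1/15}).
$$

On the ray, $E=i|\nu|^{-2}$, the sum is $O(|\nu|^{-1/15})$, and $\cot(\pi\nu)\to-i$. Hence
$$
wR_0(0)w=Q(0)+(i\pi-2\gamma)\Phi(0).
$$
For real $\nu$, the terms with $p\ne n$ add up to $O(\nu^{-1/15}\ln\nu)$,
while $2n/(n^2-\nu^2)=-\pi\cot(\pi\nu)+O(1)$. Hence
$$
wR_0(E)w=Q(0)-2\gamma\Phi(0)-\pi\cot(\pi\nu)\Phi(-n^{-2})+O(\nu^{-1/16}).
$$
The statement follows by subtraction.
\end{proof}

The last estimate is a division lemma in the spirit of Agmon \cite{Ag}.
Its proof is a version with a source term of the Kramers--Pasternack relations.

\begin{lemma}\label{lem_div}
Let $E\ge0$, $s>1$ and $g\in L^2_s(\R^3)$ with $\F_0(E)g=0$. Then $R_0(E)g\in L^2_{s-3/2}(\R^3)$.
\end{lemma}

\begin{proof}
Fix a spherical harmonic of degree $\ell$, and let $v(r)/r$ and $u(r)/r$ be the corresponding coefficients of $g$ and $R_0(E)g$.
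The function $R_0(E)g$ is locally in the Sobolev space of order $2$, so $u=O(r)$ and $u'=O(1)$ at $0$.
The map $v\mapsto u$ is a right inverse of the operator in \eqref{eq_rad}, it is symmetric for the bilinear pairing, and its values are regular at $0$.
Two such inverses differ by a multiple of $\varphi\otimes\varphi$, with $\varphi:=\varphi_\ell(E,\cdot)$.
Its kernel is therefore $\varphi(r_<)\chi(r_>)$ for some second solution $\chi$ of \eqref{eq_rad}.
Since $\int\varphi v=0$, we get
$$
u(r)=\int_r^\infty\big(\varphi(r)\chi(r')-\chi(r)\varphi(r')\big)v(r')\,\d r' .
$$
With $\varkappa:=(E+2/r)^{1/2}$, the solutions of \eqref{eq_rad} are $O(\varkappa^{-1/2})$ at infinity and their derivatives are $O(\varkappa^{1/2})$.
For $b:=2s-1>1$ it follows that $|u'|^2+\varkappa^2|u|^2=o(r^{-b})$.

We multiply the equation for $u$ by $2r^b\bar u'+(b-2)r^{b-1}\bar u$, take the real part, and integrate over $(0,X)$.
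The centrifugal term contributes only a boundary term, and all boundary terms vanish as $X\to\infty$. Thus
\begin{multline*}
\int_0^X\Big((2b-2)r^{b-1}|u'|^2+2(1+Er)r^{b-2}|u|^2-\tfrac12(b-1)(b-2)^2r^{b-3}|u|^2\Big)\d r\\
=\Re\int_0^Xv\,\big(2r^b\bar u'+(b-2)r^{b-1}\bar u\big)\,\d r+o(1).
\end{multline*}
We apply the Cauchy--Schwarz inequality and absorb $r^{b-3}|u|^2$ for large $r$. This gives
$$
\int_0^\infty r^{b-2}|u|^2\,\d r\le C\int_0^\infty r^{b+1}|v|^2\,\d r+C\int_0^Cr^{-2}|u|^2\,\d r ,
$$
where $C$ depends only on $s$.
It remains to sum over the spherical harmonics. The last term has a finite sum by Hardy's inequality.
\end{proof}

\section{The many-electron case (I)}\label{sec_I}

In this section we reduce $H$ near the energy $0$ to a perturbation of $h$.
In order to work with bounded operators, we fix $\lambda$ with $H+\lambda\ge1$ and $h+\lambda\ge1$, and set
$$
A:=(H+\lambda)^{-1},\qquad A_0:=(h+\lambda)^{-1},\qquad\zeta\equiv\zeta(E):=(E+\lambda)^{-1}.
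$$

Let $\rho_\varepsilon:=\langle\varepsilon\,\cdot\rangle$. We call a bounded operator $T$ \emph{tame} if
$\rho_\varepsilon^sT\rho_\varepsilon^{-s}\to T$ in norm as $\varepsilon\to0$, for every $s\in\R$.
A tame operator is bounded on all weighted spaces. Sums, products and adjoints of tame operators are tame.
So are inverses, when they exist: for $s>0$ and small $\varepsilon$ the operator $\rho_\varepsilon^sT\rho_\varepsilon^{-s}$ is invertible
with inverse $\rho_\varepsilon^sT^{-1}\rho_\varepsilon^{-s}$, and the case $s<0$ follows by taking adjoints.
We call $T$ \emph{short-range} if it is compact and $\rho^{s+2}T\rho^{-s}$ is bounded for every $s\in\R$.
This property is preserved under adjoints and under multiplication by tame operators.

\begin{lemma}\label{lem_sr}
The operators $A$, $A_0$, $A_0^{1/2}$ and $\J$ are tame. The operators $\J^*\J-1$ and $A\J-\J A_0$ are short-range.
\end{lemma}

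\begin{proof}
Conjugation by $\rho_\varepsilon^s$ changes the Laplacian by a first order operator with coefficients $O(\varepsilon)$.
As in the Combes--Thomas argument, $A$ and $A_0$ are therefore tame, and they map each weighted space into the corresponding weighted Sobolev space.
The change in $(h+\lambda+t)^{-1}$ is $O(\varepsilon/(1+t))$ for $t\ge0$, which settles the case of
$A_0^{1/2}=\pi^{-1}\int_0^\infty t^{-1/2}(h+\lambda+t)^{-1}\d t$.
For $\J$ we use the exponential decay of the elements of $\CC$ together with
$$
|\rho_\varepsilon(y,x)^s\rho_\varepsilon(x)^{-s}-1|\le C\varepsilon\langle y\rangle^{|s|+1}.
$$

If $\vartheta$ exchanges the last electron with the first one, then $\J^*\J-1=-(N-1)\iota^*\vartheta\iota$.
The kernel of this operator is bounded by a finite sum of terms $\|\phi(x,\cdot)\|\,\|\phi'(x',\cdot)\|$,
with $\phi,\phi'$ eigenfunctions of the ion. It is thus Hilbert--Schmidt with arbitrary polynomial weights.

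Finally $H\J-\J h=\sqrt N\,P_{\rm as}I\iota$ with
$$
I(y,x):=\frac2z\Big(\sum_{j<N}\frac1{|x-y_j|}-\sum_\alpha\frac{Z_\alpha}{|x-q_\alpha|}+\frac z{|x|}\Big).
$$
The charges in this expression add up to $0$.
Hence $|I|\le C\langle y\rangle^2\langle x\rangle^{-2}(1+\sum_q|x-q|^{-1})$, where $q$ runs over the points $y_j$, $q_\alpha$ and $0$.
By Hardy's inequality in $x$, the operator $\rho^{s+2}(H\J-\J h)A_0\rho^{-s}$ is bounded for every $s$.
We conclude since $A\J-\J A_0=-A(H\J-\J h)A_0$ and $A\rho^{-2}$ is compact.
\end{proof}

The next statement says that nothing but the channels in $\CC$ contributes to the essential spectrum up to the energy $0$.

\begin{lemma}\label{lem_ess}
For $A':=A-\J A_0\J^*$, the operator $A'\J$ is short-range and $\sup\sigma_{\rm ess}(A')<1/\lambda$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem_sr}.
Let $(\psi_n)$ be a singular sequence for $A'$ at a point $\zeta(E)>0$.
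As $\J^*A'$ is compact, we get $\J^*\psi_n\to0$, and then $(A-\zeta)\psi_n\to0$.
After replacing $\psi_n$ by $A\psi_n/\|A\psi_n\|$, we also have $(H-E)\psi_n\to0$.
In particular, $\psi_n$ and its gradient tend to $0$ locally in $L^2$.

Choose smooth functions $\chi_0,\dots,\chi_N\ge0$ on $\R^{3N}$ with $\sum_j\chi_j^2=1$ and with $\chi_0$ compactly supported.
For $j\ge1$, let $\chi_j$ be symmetric in the variables $x_i$ with $i\ne j$, homogeneous of degree $0$ outside a ball,
and equal to $0$ where $|x_j|\le\frac12\max_i|x_i|$.
Let $\Pi_j$ be the projection $1_{(-\infty,\Sigma]}(H_{N-1})$ acting on the electrons other than $j$,
and let $\epsilon_0>0$ be the distance from $\Sigma$ to the part of $\sigma(H_{N-1})$ above $\Sigma$.

We apply the IMS localization formula. The term with $\chi_0$, the localization error,
and the nuclear attraction of the electron $j$ on the support of $\chi_j$ all tend to $0$.
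Dropping the kinetic energy and the repulsion of this electron, we obtain
$$
E\ge\epsilon_0-C\sum_{j=1}^N\|\Pi_j\chi_j\psi_n\|^2+o(1).
$$
Outside a ball, $1-\chi_j$ vanishes where $|x_j|\ge2\max_{i\ne j}|x_i|$.
The decay of the eigenfunctions of the ion then implies that $\Pi_j(1-\chi_j)\psi_n\to0$.
Moreover $\|\Pi_j\psi_n\|=N^{-1/2}\|\J^*\psi_n\|\to0$.
Thus $E\ge\epsilon_0$, which means that $\zeta\le(\epsilon_0+\lambda)^{-1}$.
\end{proof}

Fix $\zeta_1\in(0,1/\lambda)$ above $\sigma_{\rm ess}(A')$, so that $\Pi:=(A'-\zeta_1)_+$ has finite rank.
Let $\chi$ be the characteristic function of a ball centred at $0$, so large that $\|\Pi-\chi\Pi\chi\|<1/\lambda-\zeta_1$.
Then $F:=(\chi\Pi\chi)^{1/2}$ is tame and short-range, and $\tilde A:=A'-F^2$ satisfies $\sup\sigma(\tilde A)<1/\lambda$.
We decrease $E_0$ so that $\zeta(E)>\sup\sigma(\tilde A)$ for $|E|\le E_0$.

Set $\M:=\K\oplus\H$, and extend $A_0$, $R(E)$ and $\F(E)$ by $0$ on the second summand.
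For admissible $E$ one has on $\M_1$
\begin{equation}\label{eq_res}
(\zeta-A_0)\big(\zeta+R(E)\big)=\zeta^2 .
\end{equation}
With $G:=(\J A_0^{1/2},F):\M\to\H$ one has $A=\tilde A+GG^*$. The effective interaction is
$$
W(E):=\zeta G^*(\zeta-\tilde A)^{-1}G-A_0 .
$$

\begin{proposition}\label{prop_red}
For $|E|\le E_0$ the operator $W(E)$ is self-adjoint and short-range, and $\rho W(E)\rho$ is Lipschitz in $E$. In addition:
\begin{enumerate}
\item[(i)] For $s\ge-1$, the map $\psi\mapsto f:=G^*\psi$ is a bijection from the solutions of $A\psi=\zeta\psi$ in $\H_s$
onto the solutions in $\M_s$ of
\begin{equation}\label{eq_eff}
(\zeta-A_0)f=W(E)f .
\end{equation}
One has $\psi-\zeta^{-1}Gf\in\H_1$.
\item[(ii)] The spectral projections $1_{(\zeta,\infty)}(A)$ and $1_{(-\infty,0)}\big(\zeta-A_0-W(E)\big)$ have the same rank.
\end{enumerate}
\end{proposition}

\begin{proof}
By the two lemmas, $G^*G-A_0$ and $\tilde AG$ are short-range. The first claims then follow from
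$$
W(E)=(G^*G-A_0)+G^*(\zeta-\tilde A)^{-1}\tilde AG ,
$$
since $(\zeta-\tilde A)^{-1}$ is tame, and hence analytic in $\zeta$ on each weighted space.

Observe that $\zeta-A_0-W(E)=\zeta\big(1-G^*(\zeta-\tilde A)^{-1}G\big)$.
The equation $A\psi=\zeta\psi$ is equivalent to $\psi=(\zeta-\tilde A)^{-1}GG^*\psi$.
The inverse map in (i) is therefore
$$
\psi=(\zeta-\tilde A)^{-1}Gf=\zeta^{-1}Gf+\zeta^{-1}(\zeta-\tilde A)^{-1}\tilde AGf .
$$
For (ii), set $V:=(\zeta-\tilde A)^{-1/2}G$. Then $A-\zeta$ is congruent to $VV^*-1$,
and the projections $1_{(1,\infty)}(VV^*)$ and $1_{(1,\infty)}(V^*V)$ have the same rank.
\end{proof}

\begin{remark}\label{rem_P}
The two lemmas remain true if one subtracts from $A$ a self-adjoint operator of finite rank whose range lies in all the spaces $\H_s$.
The whole construction can then be repeated for the modified operator.
\end{remark}

\section{The many-electron case (II)}\label{sec_II}

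In this section we define the symbol of the problem and express the scattering matrix through it.

Let $B:=\zeta^{-2}\rho W(E)\rho$, let $B_\pm$ be its positive and negative parts, and set
$$
\beta(E):=\begin{pmatrix}B_+^{1/2}w\\ B_-^{1/2}w\end{pmatrix},\qquad
\Theta:=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\text{so that}\quad W(E)=\zeta^2\beta^*\Theta\beta .
$$
The operator $\beta(E)$ is bounded from $\M_{-1}$ to $\M\oplus\M$. In this norm it is H\"older continuous of order $1/4$ in $E$,
because the square root of positive operators is H\"older continuous of order $1/2$.
It is also compact on $\M$. Indeed $Bw=\zeta^{-2}\rho W(E)$ is compact, and $B_\pm^{1/2}$ is a norm limit of polynomials in $B$ without constant term.

For admissible $E$ we define
$$
D(E):=\Theta-\beta(E)\big(\zeta+R(E)\big)\beta(E)^*,\qquad\Lambda(E):=\F(E)\beta(E)^* .
$$
The operators $D(E)-\Theta$ and $\Lambda(E)$ are compact, and they are norm continuous on $[0,E_0]$. By \eqref{eq_Im},
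\begin{equation}\label{eq_ImD}
D(E)-D(E)^*=-2\pi i\,\Lambda(E)^*\Lambda(E).
\end{equation}

\begin{lemma}\label{lem_thr}
The space $\ker(A-1/\lambda)$ lies in all the spaces $\H_s$, and its dimension is $\dim\ker D(0)<\infty$.
\end{lemma}

\begin{proof}
We take $E=0$ throughout. Let $D(0)v=0$, and set $g:=\beta^*v\in\M_1$ and $f:=(\zeta+R(0))g\in\M_{-4/5}$.
Then $v=\Theta\beta f$, so the map $v\mapsto f$ is injective and $g=\zeta^{-2}Wf$.
By \eqref{eq_res}, $f$ solves \eqref{eq_eff}.

Since $W$ is short-range, $g$ belongs to $\M_{6/5}$. By \eqref{eq_ImD} one has $\F(0)g=0$.
If $g\in\M_s$ with $s>1$, then Lemma \ref{lem_div}, applied in each channel, gives $f\in\M_{s-3/2}$, and therefore $g\in\M_{s+1/2}$.
By iteration $f$ belongs to all the spaces $\M_s$.

Conversely, let $f\in\M$ solve \eqref{eq_eff} and set $g:=\zeta^{-2}Wf$.
The equation says that $(h-E)(f-\zeta g)=g$ on the first summand of $\M$ and that $f=\zeta g$ on the second one.
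By \eqref{eq_U} we get $f=(\zeta+R(0))g$. Hence $f$ arises as above from $v:=\Theta\beta f\in\ker D(0)$.
We conclude with Proposition \ref{prop_red}.(i).
\end{proof}

Let $P$ be the orthogonal projection onto $\ker H$. \emph{From now on we replace $A$ by $A-P/\lambda$}, as allowed by Remark \ref{rem_P}.
This does not change the spectrum above $1/\lambda$.
For $E\ne0$ it does not change the solutions of $A\psi=\zeta\psi$ in $\H_{-1}$ either, since for both operators they satisfy $P\psi=0$.
The new operator does not have the eigenvalue $1/\lambda$.
By Lemma \ref{lem_thr} and the Fredholm alternative, the new operator $D(0)$ is invertible.

\begin{theorem}\label{thm_S}
Let $E\ne0$ be admissible and such that $D(E)$ is invertible, which is the case for all small $E>0$.
Then the scattering matrix exists and is given by
\begin{equation}\label{eq_S}
S(E)=1+2\pi i\,\Lambda(E)D(E)^{-1}\Lambda(E)^* .
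\end{equation}
As $E\searrow0$ it converges in norm to a unitary operator $S(0)$ on $\hh$, also given by \eqref{eq_S}, and $S(0)-1$ is compact.
\end{theorem}

\begin{proof}
We omit the argument $E$ and write $\equiv$ for equality up to a square integrable function.
For $\psi\in\H_{-1}$, the equation $H\psi=E\psi$ is equivalent to $A\psi=\zeta\psi$.
One has $A_0^{1/2}\F^*=\zeta^{1/2}\F^*$, and $(A_0^{1/2}-\zeta^{1/2})R$ is a bounded function of $h$.
Together with Lemma \ref{lem_sr} and Proposition \ref{prop_red}.(i), this shows that a solution $\psi$ has the form \eqref{eq_state}
if and only if the solution $f:=\zeta^{-1/2}G^*\psi$ of \eqref{eq_eff} satisfies $f\equiv\F^*a+Rg$.

Given such an $f$, set $g':=\zeta^{-2}Wf\in\M_1$ and $u:=f-\F^*a-(\zeta+R)g'$.
By \eqref{eq_res} one has $(\zeta-A_0)u=0$, so the second component of $u$ vanishes and $(h-E)u=0$.
Moreover $u=R(g-g')+u_0$ with $u_0\in\K$.
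Applying \eqref{eq_U} to $u_0$, we find $u=0$ and $\F g=\F g'$.
With $v:=\Theta\beta f$ we have thus obtained
$$
f=\F^*a+(\zeta+R)\beta^*v,\qquad Dv=\Lambda^*a,\qquad\F g=\Lambda v .
$$
Conversely, $v:=D^{-1}\Lambda^*a$ defines through the first formula a solution of the required form.
This proves existence, uniqueness and \eqref{eq_S}.
Unitarity follows from \eqref{eq_ImD}, and the convergence follows from the continuity of $D$ and $\Lambda$ on $[0,E_0]$.
\end{proof}

\section{The asymptotically periodic case}\label{sec_per}

We now turn to the energies $E=-\nu^{-2}$, with $\nu\notin\Z$ large.
Let $n$ be an integer nearest to $\nu$, let $1_\cl$ be the projection onto the closed channels, and set
$$
\Lambda_\nu:=\F_0(-n^{-2})1_\cl\,\beta(E)^*,\qquad\tilde D_\nu:=D(E)-c(\nu)\Lambda_\nu^*\Lambda_\nu .
$$
We write $\Lambda_\op$ and $\Lambda_\cl$ for the components of $\Lambda(0)$ in $\hh_\op\oplus\hh_\cl$,
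and $S_{\op\op},S_{\op\cl},S_{\cl\op},S_{\cl\cl}$ for the blocks of $S(0)$.
Lemma \ref{lem_F} and Proposition \ref{prop_per} imply that
\begin{equation}\label{eq_eps}
\epsilon(\nu):=\|\tilde D_\nu-D(0)\|+\|\Lambda_\nu-\Lambda_\cl\|+\|\Lambda(E)-\Lambda_\op\|\longrightarrow0
\end{equation}
as $\nu\to\infty$, and that $\epsilon(\nu)=O(\nu^{-1/16})$ if there is no open channel.
In this sense the symbol $D(-\nu^{-2})$ is asymptotically periodic, with periodic part
$$
D_\infty(\nu):=D(0)+c(\nu)\Lambda_\cl^*\Lambda_\cl .
$$

Operators of this form are easily inverted. Let $X$ be invertible, let $L$ be bounded, and set $U:=1+2\pi iLX^{-1}L^*$.
By \eqref{eq_c} one has
$$
c(\nu)^{-1}+LX^{-1}L^*=\frac1{2\pi i}\big(U-\e^{-2\pi i\nu}\big).
$$
Therefore $L$ maps $\ker(X+c(\nu)L^*L)$ bijectively onto $\ker(U-\e^{-2\pi i\nu})$.
If $U-\e^{-2\pi i\nu}$ is invertible, then
\begin{equation}\label{eq_Wood}
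\big(X+c(\nu)L^*L\big)^{-1}=X^{-1}-2\pi i\,X^{-1}L^*\big(U-\e^{-2\pi i\nu}\big)^{-1}LX^{-1}.
\end{equation}

The first consequence is Seaton's formula for the scattering matrix below an excited level of the ion.

\begin{theorem}\label{thm_per}
Let $K\ge1$. For all large enough $\nu\notin\Z$ with $\|(S_{\cl\cl}-\e^{-2\pi i\nu})^{-1}\|\le K$,
the scattering matrix $S(-\nu^{-2})$ exists, and
$$
\big\|S(-\nu^{-2})-S_\infty(\nu)\big\|\le CK^2\epsilon(\nu),\qquad
S_\infty(\nu):=S_{\op\op}-S_{\op\cl}\big(S_{\cl\cl}-\e^{-2\pi i\nu}\big)^{-1}S_{\cl\op}.
$$
\end{theorem}

\begin{proof}
Take $X=\tilde D_\nu$ and $L=\Lambda_\nu$. By \eqref{eq_eps} one has $U=S_{\cl\cl}+O(\epsilon(\nu))$.
Hence $D(-\nu^{-2})$ is invertible for large $\nu$, with inverse given by \eqref{eq_Wood}.
We insert this expression in \eqref{eq_S} and use \eqref{eq_eps} again.
\end{proof}

Since $S_{\cl\cl}-1$ is compact, the values of $\nu$ at which $S_\infty$ is undefined can accumulate only at the integers.

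Assume now that there is no open channel. This means either that $\Sigma=\inf\sigma(H_{N-1})$,
or that we work in a symmetry class which does not occur in $\hh_\op$.
Then $S(0)=S_{\cl\cl}$, and the operators $D(-\nu^{-2})$ and $D_\infty(\nu)$ are self-adjoint.

For an invertible self-adjoint operator $X$ with $X-\Theta$ compact, let $\ind(X)$ be the index of the pair of projections
$\big(1_{(-\infty,0)}(X),1_{(-\infty,0)}(\Theta)\big)$, see \cite{ASS}.
This integer is constant along continuous paths of such operators, and it increases by $1$ when a simple eigenvalue crosses $0$ downwards.
Its use in the Birman--Schwinger principle goes back to \cite{GM,Pu}. We set
$$
d(\nu):=\dist\big(\e^{-2\pi i\nu},\sigma(S(0))\big),\qquad
\xi(\nu):=\ind\big(D_\infty(\nu)\big)\quad\text{if }\nu\notin\Z\text{ and }d(\nu)>0 .
$$
By \eqref{eq_Wood} the function $\xi$ is well defined, and it is $1$-periodic.
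Let $\NN(\nu)$ and $\NN_0(\nu)$ be the numbers of eigenvalues of $H$ and of $h$ below $-\nu^{-2}$, counted with multiplicity.
Our index theorem reads:

\begin{theorem}\label{thm_index}
Assume that there is no open channel.
\begin{enumerate}
\item[(i)] If $0<\theta<\theta'<1$ and $d(\theta),d(\theta')>0$, then
$$
\xi(\theta')-\xi(\theta)=\sum_{\theta<t<\theta'}\dim\ker\big(S(0)-\e^{-2\pi it}\big).
$$
\item[(ii)] There is $C>0$ such that, for all large $\nu\notin\Z$ with $d(\nu)\ge C\nu^{-1/16}$,
the number $-\nu^{-2}$ is not an eigenvalue of $H$, and
$$
\NN(\nu)=\NN_0(\nu)+\xi(\nu).
$$
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Write $\Lambda:=\Lambda(0)$. This operator maps $\ker D_\infty(t)$ bijectively onto $\ker(S(0)-\e^{-2\pi it})$.
The derivative $D_\infty'(t)=-\pi^2\sin^{-2}(\pi t)\Lambda^*\Lambda$ is therefore negative definite on $\ker D_\infty(t)$.
By first order perturbation theory, exactly $\dim\ker D_\infty(t)$ eigenvalues cross $0$ at $t$, all of them downwards.

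(ii) For $t\in[0,1]$ set
$$
L_t:=(1-t)\Lambda+t\Lambda_\nu,\qquad X_t:=\Re\big((1-t)D(0)+t\tilde D_\nu\big)-i\pi L_t^*L_t .
$$
The operators $X_t+c(\nu)L_t^*L_t$ are self-adjoint, differ from $\Theta$ by compact operators, and join $D_\infty(\nu)$ to $D(E)$, where $E=-\nu^{-2}$.
By \eqref{eq_ImD} and \eqref{eq_eps} one has $X_t=D(0)+O(\nu^{-1/16})$, and hence
$$
1+2\pi iL_tX_t^{-1}L_t^*=S(0)+O(\nu^{-1/16}).
$$
As $S(0)$ is unitary, \eqref{eq_Wood} shows that the whole path is invertible if $C$ is large enough.
Thus $\ind(D(E))=\xi(\nu)$.

The operator $T:=\zeta-A_0$ is invertible, and its negative spectral subspace has dimension $\NN_0(\nu)$.
By taking the two Schur complements, we see that
$$
\begin{pmatrix}T&\zeta\beta^*\\ \zeta\beta&\Theta\end{pmatrix}
$$
is congruent both to $T\oplus D(E)$ and to $(T-W(E))\oplus\Theta$.
In particular $T-W(E)$ is invertible, and $E$ is not an eigenvalue of $H$ by Proposition \ref{prop_red}.(i).

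The two congruences are given by triangular matrices with identities on the diagonal and a compact entry off the diagonal.
Scaling this entry joins them to the identity.
So the negative spectral projections of $T\oplus D(E)$ and of $(T-W(E))\oplus\Theta$ have the same index relative to $0\oplus1_{(-\infty,0)}(\Theta)$.
The first index is $\NN_0(\nu)+\ind(D(E))$. The second one is $\NN(\nu)$, by Proposition \ref{prop_red}.(ii).
\end{proof}

For the lowest threshold and the whole space $\H$ one has $\NN_0(\nu)=\dim\CC\sum_{n<\nu}n^2$, which gives \eqref{eq_intro}.
As $\NN$ is monotone, Rydberg's formula and Seaton's relation follow at once.

\begin{corollary}\label{cor_Ryd}
Let $\Sigma=\inf\sigma(H_{N-1})$, and write the negative eigenvalues of $H$ as $-\nu^{-2}$.
They satisfy $d(\nu)=O(\nu^{-1/16})$. In addition:
\begin{enumerate}
\item[(i)] Let $\e^{2\pi i\mu}\ne1$ be an eigenvalue of $S(0)$ of multiplicity $k$, and let $\varepsilon>0$ be small.
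For all large $n$ there are exactly $k$ eigenvalues with $|\nu-n+\mu|<\varepsilon$, and they satisfy
$$
\nu=n-\mu+O(n^{-1/16}).
$$
\item[(ii)] Let $\theta\in(0,1)$ with $d(\theta)>0$.
For all large $n$ there are exactly $n^2\dim\CC$ eigenvalues with $n-1+\theta<\nu<n+\theta$.
\end{enumerate}
\end{corollary}

\section{The atomic case}\label{sec_atom}

In this section there is a single nucleus, located at $0$, and $\Sigma$ is any discrete level of the ion.
We fix an irreducible representation $\tau$ of $O(3)\times SU(2)$, namely an orbital angular momentum, a parity and a spin.
As $\CC$ is finite dimensional, $\tau$ occurs in $\hh$ with finite multiplicity. Let $k$ be its multiplicity in $\hh_\cl$.
On the corresponding multiplicity spaces $S(0)$ acts as a unitary matrix $S^\tau$, with a block $S^\tau_{\cl\cl}$ of size $k$.
The matrices $S^\tau(E)$ and $S^\tau_\infty(\nu)$ are defined in the same way.
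We denote by $\wn$ the winding number over one period of a $1$-periodic function.

\begin{theorem}\label{thm_atom}
\begin{enumerate}
\item[(i)] Assume that $\tau$ does not occur in $\hh_\op$, and let $\e^{2\pi i\mu_1},\dots,\e^{2\pi i\mu_k}$ be the eigenvalues of $S^\tau$.
Apart from finitely many of them, the multiplets of type $\tau$ of $H_N$ below $\Sigma$ form $k$ series, with energies
$$
E_{n,j}=\Sigma-\frac1{\big(n-\mu_j+O(n^{-1/16})\big)^2},\qquad j=1,\dots,k,\quad n\ge n_0 .
$$
\item[(ii)] Assume that $S^\tau_{\cl\cl}$ has no eigenvalue of modulus $1$.
Then $S^\tau(-\nu^{-2})-S^\tau_\infty(\nu)\to0$ as $\nu\to\infty$ in $\R\setminus\Z$, and
$$
\wn\big(\det S^\tau_\infty\big)=k .
$$
\end{enumerate}
\end{theorem}

\begin{proof}
(i) We apply Theorem \ref{thm_index} in the class $\tau$ and divide all numbers by $\dim\tau$.
For large $n$, the eigenspace of $h$ at $-n^{-2}$ contains $\tau$ exactly $k$ times.
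The function $\NN_0+\xi$ jumps by $\dim\ker(S^\tau-\e^{-2\pi it})$ at each $t\notin\Z$.
By periodicity, its jump at a large integer is
$$
k-\big(\xi(1^-)-\xi(0^+)\big)=\dim\ker(S^\tau-1).
$$
For large $\nu$ it is therefore the counting function of the numbers $n-\mu_j$, up to an additive constant.
The monotone function $\NN$ coincides with it outside intervals of length $O(\nu^{-1/16})$ around these numbers and outside $\Z$.
This proves the claim.

(ii) The matrix $S^\tau_{\cl\cl}$ is a contraction, so its spectrum lies in the open unit disc.
Hence Theorem \ref{thm_per} applies in the class $\tau$ with one constant $K$ for all $\nu$.
Set $\omega:=\e^{-2\pi i\nu}$. We compute the determinant of $S^\tau-(0\oplus\omega)$ first by a Schur complement and then by using the unitarity of $S^\tau$. This gives
$$
\det(S^\tau_{\cl\cl}-\omega)\,\det S^\tau_\infty(\nu)=\det S^\tau\,\det\big(1-\omega(S^{\tau}_{\cl\cl})^*\big).
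$$
The right-hand side has winding number $0$, while $\det(S^\tau_{\cl\cl}-\omega)$ has winding number $-k$.
\end{proof}

\begin{remark}
Consider two electrons and a nucleus of charge $Z>1$.
At the lowest threshold one has $k=1$ for each angular momentum $L$, with parity $(-1)^L$ and spin $0$ or $1$.
In atomic units, the levels of such a class are therefore
$$
-\frac{Z^2}2-\frac{(Z-1)^2}{2\big(n-\mu+O(n^{-1/16})\big)^2},
$$
where $\pi\mu$ is, modulo $\pi$, the limit of the phase shift of this class.
The classes with $L\ge1$ and parity $(-1)^{L+1}$ do not couple to the ground state of the ion.
For them, statement (i) applies at the second threshold, again with $k=1$.
It gives the same formula with $Z^2/8$ in place of $Z^2/2$, for eigenvalues which are embedded in the continuous spectrum of $H_2$.
\end{remark}

\end{document}
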